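\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Haus}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\lD}[1]{\underline{D}^{#1}}
\newcommand{\res}{\mathbin{\llcorner}}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lower density greater than one half]{Purely unrectifiable sets with lower density greater than one half}
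\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Besicovitch conjectured that a planar set of finite length is rectifiable if its lower density exceeds $1/2$ almost everywhere, and Preiss and Ti\v{s}er extended the conjecture to all dimensions and all metric spaces. We show that the conjecture for \emph{one-dimensional sets in metric spaces} is false, and that it already fails in a finite-dimensional normed space. A bi-Lipschitz copy of the four-corner Cantor set in $\ell_\infty^n$ has lower density at least $0.503$ at every point. The example transfers to every Carnot group of large rank with a suitable homogeneous norm. In a second result, we show that the conjecture for $k$-dimensional sets in \emph{Euclidean space} $\RR^n$ is false whenever $2\leq k<n$. The case of one-dimensional sets in Euclidean space remains open.
\end{abstract}

\maketitle

\tableofcontents

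\section{Introduction}

A basic task in geometric measure theory is to recognize the rectifiable part of a measure from its behavior near individual points. This is an instance of the identification problem of \cite{ident}. For rectifiable curves and arbitrary locally finite measures, it was solved in Euclidean space by Badger and Schul \cite{BS} and in Carnot groups by Badger, Li, and Zimmerman \cite{BLZ}. Both solutions combine the lower density with a Jones function, which measures flatness. For Hausdorff measure on a set of finite length, no measurement of flatness is needed: the rectifiable part is the set where the lower density is large enough. The question of how large goes back to Besicovitch \cite{Bes28,Bes38}, and the expected answer has been $1/2$. In this paper, we prove that this answer is wrong for curves in normed spaces and for surfaces in Euclidean space.

Let $\omega_k$ be the volume of the unit ball in $\RR^k$, and normalize the Hausdorff measure $\Haus^k$ on a metric space $X$ by assigning the weight $\omega_k(\diam U/2)^k$ to a covering set $U$. A Borel set $E\subset X$ is \emph{$k$-rectifiable} if countably many Lipschitz images of subsets of $\RR^k$ cover $\Haus^k$-almost all of $E$. It is \emph{purely $k$-unrectifiable} if it meets each such image in an $\Haus^k$-null set. The \emph{lower $k$-density} of $E$ at $x$ is
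\[
\lD{k}(E,x)=\liminf_{r\downarrow0}\frac{\Haus^k(E\cap B(x,r))}{\omega_kr^k},
\]
where $B(x,r)$ is the closed ball. Following Preiss and Ti\v{s}er \cite{PT}, let $\sigma_k(X)$ be the infimum of the numbers $\sigma\geq0$ with the following property: if $E\subset X$ is Borel, $\Haus^k(E)<\infty$, and $\lD{k}(E,x)>\sigma$ at $\Haus^k$-a.e.~$x\in E$, then $E$ is $k$-rectifiable. Rectifiable sets of finite measure have density $1$ almost everywhere \cite{Kirchheim}. Thus, whenever $\sigma_k(X)<\sigma<1$, the condition $\lD{k}(E,x)>\sigma$ identifies the rectifiable part of $\Haus^k\res E$.

Besicovitch's conjecture is that $\sigma_1(\RR^2)=1/2$. The generalized conjecture of \cite{PT} is that $\sigma_k(X)\leq1/2$ for every $k$ and $X$. Our main result disproves it in dimension one. We write $\ell_p^n$ for $\RR^n$ with the $p$-norm.

\begin{theorem}\label{t-main}
There exist $n\in\NN$ and a compact set $E\subset\ell_\infty^n$, bi-Lipschitz equivalent to the four-corner Cantor set, such that $0<\Haus^1(E)<\infty$, $E$ is purely $1$-unrectifiable, and
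\[
\lD1(E,x)\geq0.503\quad\text{for every }x\in E.
\]
In particular, $\sigma_1(\ell_\infty^n)>1/2$.
\end{theorem}

The example persists for some smooth, uniformly convex norms and in nonabelian groups.

\begin{corollary}\label{c-main}
Let $n$ be as in Theorem \ref{t-main}. Then $\sigma_1(\ell_p^n)>1/2$ for all sufficiently large $p<\infty$. Moreover, every Carnot group $G$ whose first layer has dimension at least $n$ admits a homogeneous norm for which $\sigma_1(G)>1/2$.
\end{corollary}

Let us recall what was known. Besicovitch \cite{Bes38} proved that $\sigma_1(\RR^2)\leq3/4$. His example in \cite{Bes28}, analyzed by Dickinson \cite{Dickinson}, gives $\sigma_1(\RR^2)\geq1/2$. Preiss and Ti\v{s}er \cite{PT} proved that
\[
\sigma_1(X)\leq\frac{2+\sqrt{46}}{12}<0.732
\]
in every metric space. Farag \cite{Farag} obtained the threshold $1/2$ under an additional flatness hypothesis. More recently, De Lellis, Glaudo, Massaccesi, and Vittone \cite{DGMV} lowered the bound in the plane to $7/10$, improved the bound in general metric spaces, and introduced a family of variational problems designed to give further improvements. To our knowledge, no metric space with $\sigma_1(X)>1/2$ was previously known. By Theorem \ref{t-main}, an argument that is valid in all finite-dimensional normed spaces cannot reach $1/2$.

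The proof starts from the role of endpoints. Consider an arc with a measure that gives each set at most its diameter, and parameterize the arc by measure. If the ball of radius $r$ about some point contains only an initial subarc of diameter $r$, then it has measure at most $r$, and its density ratio is at most $1/2$. We construct a ray on which this never happens (Proposition \ref{p:ray}). Each initial subarc $[0,t]$ has diameter $t$, attained between $t$ and an earlier point $\xi(t)$. However, $\xi(t)$ moves quickly as $t$ increases. Seen from any fixed point, the ray turns back soon after attaining such an extremal distance, and so every ball collects some extra mass. With two of these rays we can open a gap in a line without changing the line at large scales. Opening a gap at every dyadic rational then produces a Cantor set. The general plan of repeating one modification at all scales is that of Besicovitch's example; the new ingredient is the ray.

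In higher dimensions, work of Marstrand \cite{Marstrand}, Mattila \cite{Mattila75}, and Preiss \cite{Preiss} shows that $\sigma_k(\RR^n)<1$. Counterexamples to the generalized conjecture were found by Schechter \cite{Schechter}, for $k=2$ and a specially constructed metric on the line, and by Rigot \cite{Rigot}, for certain Carnot groups with $k$ equal to their Hausdorff dimension. These examples use non-Euclidean metrics, and they do not apply to $k=1$. Our second theorem shows that for $k\geq2$ the conjecture fails in Euclidean space itself, in every dimension and codimension.

\begin{theorem}\label{t-euclid}
For every $k\geq2$, there exist $\sigma>1/2$ and a compact set $X\subset\RR^2$ such that $E=X\times[0,1]^{k-1}\subset\RR^{k+1}$ is purely $k$-unrectifiable, $0<\Haus^k(E)<\infty$, and
\[
\lD{k}(E,x)\geq\sigma\quad\text{at $\Haus^k$-a.e.~}x\in E
\]
with respect to the Euclidean metric. In particular, $\sigma_k(\RR^n)>1/2$ whenever $2\leq k<n$.
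\end{theorem}

Here the ray is replaced by a half-space whose edge is curled into a slow logarithmic spiral. Curling increases the measure of balls centered at the edge. It also increases the largest measure of a set of given diameter, but when $k\geq2$ this second effect is strictly smaller.

\begin{remark}
We do not decide Besicovitch's original conjecture, nor whether $\sigma_1(\RR^n)=1/2$ for the Euclidean norm when $n\geq3$. The metric in Proposition \ref{p:ray} is built from a supremum norm, and the proof of Theorem \ref{t-euclid} needs $k\geq2$. We have not tried to optimize the constants or the dimension $n$ in Theorem \ref{t-main}.
\end{remark}

The paper proceeds as follows. Standard facts are gathered in \S\ref{s-prelim}. In \S\ref{s-iterate}, we show that density estimates for a line with one gap pass to a Cantor set with gaps at all scales. We construct the ray in \S\ref{s-ray} and use it to open gaps in \S\ref{s-gaps}. The resulting metric space is embedded in $\ell_\infty^n$ in \S\ref{s-embed}. Theorem \ref{t-main} and Corollary \ref{c-main} are proved in \S\ref{s-proof}. Theorem \ref{t-euclid} is proved in \S\ref{s-euclid}, which depends only on \S\S\ref{s-prelim}--\ref{s-iterate}.

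\section{Preliminaries}\label{s-prelim}

\subsection{Implicit constants and notation}
The notation $a\lesssim b$ means that $a\leq Cb$ for a constant $C$ whose dependence is stated where it is used, and $a\sim b$ means $a\lesssim b\lesssim a$. The Lebesgue measure of a set $U\subset\RR^k$ is $|U|$. We put $t_+=\max\{t,0\}$ and $\RR^*=\RR\setminus\{0\}$. If $(X,d)$ is a metric space, then $X\times\RR^{k-1}$ always carries the metric $(d(x,x')^2+|y-y'|^2)^{1/2}$. When $k=1$, this product is just $X$.

\subsection{Hausdorff measures and densities}
We never need to compute a Hausdorff measure exactly, because of the following comparison.

\begin{lemma}\label{l:compare}
Let $\mu$ be a Borel measure on a metric space $Y$, and let $A,b,r_0>0$. Suppose that $\mu(U)\leq A\omega_k(\diam U/2)^k$ for every bounded Borel set $U$, and that $\mu(B(y,r))\geq b\omega_kr^k$ for all $y\in Y$ and $0<r<r_0$. Then $\Haus^k$ is finite on bounded subsets of $Y$, and $\lD{k}(Y,y)\geq b/A$ for every $y\in Y$.
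\end{lemma}

\begin{proof}
The first hypothesis gives $\mu\leq A\Haus^k$ on Borel sets, and the density bound follows. Together, the hypotheses show that a $3r$-separated subset of a fixed bounded set has $O(r^{-k})$ points as $r\downarrow0$. This gives finiteness.
\end{proof}

If $F$ is a bijection from $(Y,d)$ to $(Y',d')$ and $l_1d(x,y)\leq d'(F(x),F(y))\leq l_2d(x,y)$ for all $x,y$, then $B(F(y),r)\supset F(B(y,r/l_2))$. Hence
\begin{equation}\label{e:distort}
\lD{k}(Y',F(y))\geq(l_1/l_2)^k\,\lD{k}(Y,y).
\end{equation}

\subsection{Cantor sets}
Let $\cC=\{0,1\}^{\NN}$ with the metric $2^{-|x\wedge y|}$, where $|x\wedge y|$ is the length of the longest common initial word of $x$ and $y$. The \emph{four-corner Cantor set} is $C\times C\subset\RR^2$, where $C\subset[0,1]$ is the middle-half Cantor set. Grouping digits in pairs gives a bi-Lipschitz map from $\cC$ onto $C\times C$.

\begin{lemma}\label{l:pu}
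If $X$ is bi-Lipschitz equivalent to $\cC$, then $X\times\RR^{k-1}$ is purely $k$-unrectifiable for every $k\geq1$.
\end{lemma}

\begin{proof}
By bi-Lipschitz invariance, we may take $X=C\times C$. The projection of $C\times C\times\RR^{k-1}$ onto each coordinate hyperplane of $\RR^{k+1}$ is Lebesgue null. A $k$-rectifiable set with this property is $\Haus^k$-null; see \cite[3.2.27]{Federer}.
\end{proof}

\subsection{The isodiametric inequality}
If $K\subset\RR^k$ is compact and $\diam K\leq D$, then the Brunn--Minkowski inequality gives
\begin{equation}\label{e:BM}
|K|\leq2^{-k}|K-K|\leq\omega_k(D/2)^k.
\end{equation}
The first and last quantities are equal only when $K$ is a ball of diameter $D$; see \cite[Chapter 7]{Schneider}, applied to the convex hull of $K$. We need a qualitative form of stability.

\begin{lemma}\label{l:stable}
For every $k\geq1$ and $\kappa>0$, there exists $\beta>0$ such that every compact set $K\subset\RR^k$ with $\diam K\leq D$ and $|K|\geq(1-\beta)\omega_k(D/2)^k$ lies within Hausdorff distance $\kappa D$ of a closed ball of diameter $D$.
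\end{lemma}

\begin{proof}
Take $D=1$. A sequence of counterexamples with $\beta\to0$ has, after translations, a subsequence converging in the Hausdorff metric. Lebesgue measure is upper semicontinuous under this convergence. The limit therefore gives equality in \eqref{e:BM} and is a ball, which is a contradiction.
\end{proof}

\section{Iterating a line with a gap}\label{s-iterate}

Both of our examples look, at each location and scale, like a rescaled piece of a single model space. In this section, we reduce the density estimates to estimates on the model.

\begin{definition}
A \emph{gap metric} is a metric $\rho$ on $\RR^*$ such that, for some $\Lambda\geq1$,
\begin{equation}\label{e:gap}
\Lambda^{-1}\big(|s-t|+\chi_{\{st<0\}}\big)\leq\rho(s,t)\leq\Lambda\big(|s-t|+\chi_{\{st<0\}}\big)\quad\text{for all }s,t\in\RR^*.
\end{equation}
For $k\geq1$, with diameters and balls taken in $(\RR^*,\rho)\times\RR^{k-1}$, define
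\[
A_k(\rho)=\sup_U\frac{|U|}{\omega_k(\diam U/2)^k},\qquad b_k(\rho)=\inf_{x,r}\frac{|B(x,r)|}{\omega_kr^k}.
\]
Here $U$ ranges over bounded Borel sets of positive diameter, $x$ ranges over $\RR^*\times\RR^{k-1}$, and $r$ ranges over $(0,\infty)$.
\end{definition}

Let $\cZ_0=\ZZ$ and $\cZ_j=2^{-j}\ZZ\setminus2^{1-j}\ZZ$ for $j\geq1$, and let $\Omega$ be the set of real numbers that are not dyadic rationals. Given a gap metric $\rho$ and a parameter $a>0$, put $a_j=a2^{-j}$ and
\[
\rho_z(s,t)=a_j\,\rho\Big(\frac{s-z}{a_j},\frac{t-z}{a_j}\Big)\quad\text{for }z\in\cZ_j.
\]
Thus $\rho_z$ is a copy of $\rho$ with a gap of size about $a_j$ at $z$. By scaling, the bounds expressed by $A_k(\rho)$ and $b_k(\rho)$ also hold for each $\rho_z$.

\begin{definition}
Let $a,\delta\in(0,1)$ and $M>0$. An \emph{iteration of $\rho$ with parameters $(a,\delta,M)$} is a sequence $(d_j)_{j\geq0}$ of pseudometrics on $\Omega$ such that, for every $j\geq0$:
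\begin{enumerate}
\item[(I)] $|d_{j+1}-d_j|\leq Ma_j$ on $\Omega\times\Omega$;
\item[(II)] for every interval $J$ with $|J|\leq\delta2^{-j}$, there exists $z\in2^{-j}\ZZ$ such that $d_j=\rho_z$ on $J\cap\Omega$ and $J\cap2^{-j}\ZZ\subset\{z\}$.
\end{enumerate}
\end{definition}

\begin{proposition}[transfer of density]\label{p:transfer}
Let $\rho$ be a gap metric, let $k\geq1$, $\delta\in(0,1)$, and $M>0$, and let $\sigma<b_k(\rho)/A_k(\rho)$. The following holds for all sufficiently small $a>0$. If $(d_j)$ is an iteration of $\rho$ with parameters $(a,\delta,M)$ and $d=\lim_jd_j$, then there is a dyadic interval $I$ such that:
\begin{enumerate}
\item $d$ is a metric on $I\cap\Omega$, and its completion $X$ is bi-Lipschitz equivalent to $\cC$;
\item on $Y=X\times\RR^{k-1}$, the measure $\Haus^k$ is finite on bounded sets, and $\lD{k}(Y,x)\geq\sigma$ for every $x\in Y$.
\end{enumerate}
\end{proposition}

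\begin{proof}
Let $\Lambda$ be as in \eqref{e:gap}, put $\eta=4Ma/\delta$, and assume that $2\Lambda\eta<1$. Fix a dyadic interval $I$ whose concentric triple $3I$ has length at most $\delta$. Given a nondegenerate interval $J\subset3I$, choose $j\geq0$ with $\delta2^{-j-1}<|J|\leq\delta2^{-j}$, and let $z$ be given by (II). By (I), we have $|d-d_j|\leq2Ma_j$, and so
\begin{equation}\label{e:model}
|d(s,t)-\rho_z(s,t)|\leq\eta|J|\quad\text{for all }s,t\in J\cap\Omega.
\end{equation}

\emph{The Cantor Set.} Let $s<t$ belong to $3I\cap\Omega$, and take $J=[s,t]$. Since $\rho_z(s,t)\geq|J|/\Lambda$, \eqref{e:model} gives $\frac12\rho_z(s,t)\leq d(s,t)\leq2\rho_z(s,t)$. In particular,
\begin{equation}\label{e:lower}
d(s,t)\geq|s-t|/(2\Lambda).
\end{equation}
Let $i\geq0$ be the least integer such that $J$ meets $2^{-i}\ZZ$. Then $|J|\leq2^{1-i}$. If $i\leq j$, then $z\in J\cap\cZ_i$ by (II), and $\rho_z(s,t)\sim|J|+a2^{-i}$. If $i>j$, then $z\notin J$, so $\rho_z(s,t)\sim|J|$, and $|J|>\delta2^{-i}$. In both cases,
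\[
d(s,t)\sim2^{-i},
\]
with constants depending on $a$, $\delta$, and $\Lambda$. Binary expansion relative to $I$ is therefore a bi-Lipschitz map from $(I\cap\Omega,d)$ onto a dense subset of $\cC$. This proves (1). It also shows that $I\cap\Omega$ lies at some positive $d$-distance $r_1$ from $(3I\setminus I)\cap\Omega$, and that the inclusion of $I\cap\Omega\subset\RR$ into $X$ is continuous. Let $\mu$ be the image in $Y$ of Lebesgue measure on $Y_0=(I\cap\Omega)\times\RR^{k-1}$.

\emph{Sets of Given Diameter.} Let $U\subset Y$ be a Borel set of diameter $D<\infty$. By \eqref{e:lower}, the first coordinates of the points of $U\cap Y_0$ lie in an interval $J\subset3I$ of length at most $2\Lambda D$. If $J$ is degenerate, then $\mu(U)=0$. Otherwise, \eqref{e:model} shows that $U\cap Y_0$ has diameter at most $(1+2\Lambda\eta)D$ for the product metric associated with $\rho_z$. Hence
\[
\mu(U)\leq A_k(\rho)(1+2\Lambda\eta)^k\,\omega_k(D/2)^k.
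\]

\emph{Balls.} Let $x=(s,y)\in Y_0$ and $r<r_0:=\min\{r_1,|I|/\Lambda\}$, and take $J=[s-\Lambda r,s+\Lambda r]\subset3I$. Let $B'$ be the ball about $x$ of radius $(1-2\Lambda\eta)r$ for the product metric associated with $\rho_z$. By \eqref{e:gap}, $B'\subset J\times\RR^{k-1}$. By \eqref{e:model}, each point of $B'$ with first coordinate in $\Omega$ lies within distance $r$ of $x$ for the product metric associated with $d$. Since $r<r_1$, it belongs to $Y_0$. Thus
\[
\mu(B(x,r))\geq b_k(\rho)(1-2\Lambda\eta)^k\,\omega_kr^k.
\]
This bound extends to all $x\in Y$, because $Y_0$ is dense and $B(x,r)$ contains the ball of radius $r-\dist(x,x')$ about $x'$. When $a$ is small enough, Lemma \ref{l:compare} gives (2).
\end{proof}

\section{A ray with large density at every point and scale}\label{s-ray}

From here through \S\ref{s-proof}, we fix the constants
\[
L=\frac75,\qquad m=\frac{2L}{3}=\frac{14}{15},\qquad c=\frac{275}{273}.
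\]
This section is devoted to the following proposition. The essential point is that $c>1$.

\begin{proposition}\label{p:ray}
There is a metric $\tau$ on $[0,\infty)$ such that:
\begin{enumerate}
\item $\min\{L(t-s),mt\}\leq\tau(s,t)\leq\min\{L(t-s),t\}$ whenever $0\leq s\leq t$;
\item $|U|\leq\diam_\tau U$ for every bounded Borel set $U\subset[0,\infty)$;
\item $|B_\tau(s,r)|\geq cr$ for all $s\geq0$ and $r>0$.
\end{enumerate}
\end{proposition}

\subsection{The construction}
Let $q=23/20$. For $j\in\ZZ$, define the affine function
\[
\xi_j(p)=\frac{q^j}{14}+\frac{12}{7}(p-q^j),
\]
and put $\xi(p)=\xi_j(p)$ when $q^j\leq p<q^{j+1}$. The ratio $\xi_j(p)/p$ increases from $1/14$ to $2/7$ on $[q^j,q^{j+1}]$. Hence
\begin{equation}\label{e:xi}
p/14\leq\xi(p)\leq2p/7\quad\text{for all }p>0.
\end{equation}
For $p>0$ and $t\geq0$, define
\[
T_p(t)=\big(mp-L|t-p|\big)_+,\qquad W_p(t)=\big(p/15-L|t-\xi(p)|\big)_+,\qquad f_p=T_p-W_p.
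\]
The support of $T_p$ is $[p/3,5p/3]$. The support of $W_p$ is the interval of radius $p/21$ about $\xi(p)$, which lies in $[p/42,p/3]$ by \eqref{e:xi}. Thus the graph of $f_p$ consists of a well followed by a tent, and $f_p$ is $L$-Lipschitz. Since $L>m$ and $p/15\leq m\xi(p)$, we also have
\begin{equation}\label{e:below}
T_p(t)\leq mt\quad\text{and}\quad W_p(t)\leq mt\quad\text{for all }t\geq0.
\end{equation}
We set
\[
\tau(s,t)=\sup_{p>0}|f_p(s)-f_p(t)|.
\]
This is a pseudometric, and $\tau(s,t)\leq L|s-t|$.

Let $0\leq s<t$. Taking $p=t$ gives
\[
\tau(s,t)\geq mt-T_t(s)=\min\{L(t-s),mt\},
\]
so $\tau$ is a metric. For general $p$, if $f_p(s)$ and $f_p(t)$ do not have opposite signs, then $|f_p(s)-f_p(t)|\leq mt$ by \eqref{e:below}. Otherwise $s$ lies in the well and $t$ lies in the tent. Since $m+1/15=1$, we obtain
\begin{equation}\label{e:tau-upper}
\tau(s,t)\leq\max\Big\{mt,\ \sup_{p>0}\big(p-L|t-p|-L|s-\xi(p)|\big)\Big\}.
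\end{equation}
The right side is at most $t$, because $L\geq1$. This proves Proposition \ref{p:ray}(1).

\subsection{Sets of given diameter}
We next prove (2). By (1), $\tau$ is bi-Lipschitz equivalent to the usual metric, so we may assume that $U$ is compact and nonempty. Let $t=\max U$ and $D=\diam_\tau U$. If $D\geq t$, there is nothing to prove. Otherwise, we use that
\[
f_t(s)\geq f_t(t)-D=mt-D\quad\text{for all }s\in U.
\]
If $D<mt$, this forces $U\subset[t-D/L,t]$, and so $|U|\leq D$. If $mt\leq D<t$, it shows that $U$ misses the set $\{W_t>D-mt\}$. That set is a subinterval of $[0,t]$ of length $2(t-D)/L\geq t-D$. Again $|U|\leq D$.

\subsection{Balls}
To prove (3), fix $s\geq0$. For each $j\in\ZZ$, let $p_j$ be the point of $[q^j,q^{j+1}]$ at which $|\xi_j(p)-s|$ is least. Define
\[
\Phi(t)=\max_{j\in\ZZ}\big(p_j-L|t-p_j|\big)\quad\text{for }t>0.
\]
We will show that this zigzag function bounds the distance from $s$, and then measure its sublevel sets. First we check that its peaks are well separated.

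\begin{lemma}\label{l:spacing}
For every $j\in\ZZ$, we have $p_{j+1}=(1+x_j)p_j$ with $1/8\leq x_j\leq3/20$.
\end{lemma}

\begin{proof}
The solution of $\xi_j(p)=s$ is $p=\frac{23}{24}q^j+\frac7{12}s$. Put $w=\frac{23}{24}+\frac{7}{12}sq^{-j}$. Then $p_j/q^j$ is the point of $[1,q]$ nearest to $w$. As $w$ is nonincreasing in $j$, so is $p_j/q^j$, and hence $p_{j+1}\leq qp_j$.

Since $\frac{23}{24}(q-1)=q/8$, the number $p_{j+1}/q^j$ is the point of $[q,q^2]$ nearest to $w+q/8$. If $w\leq1$, then $p_{j+1}/p_j\geq q>9/8$. If $w>1$, then $p_j/q^j=w':=\min\{w,q\}$, and
\[
p_{j+1}/q^j\geq\min\{w'+q/8,q^2\}\geq\tfrac98w'.\qedhere
\]
\end{proof}

Because $L>1$, only the indices $j$ and $j+1$ contribute to $\Phi$ on $[p_j,p_{j+1}]$. Intersecting the two corresponding lines gives
\begin{equation}\label{e:valley}
\Phi(t)=r_j+L|t-t_j|\ \text{ on }[p_j,p_{j+1}],\qquad t_j=\Big(1+\frac{x_j}7\Big)p_j,\quad r_j=\Big(1-\frac{x_j}5\Big)p_j.
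\end{equation}

\begin{lemma}\label{l:zigzag}
For every $t>s$, we have $\tau(s,t)\leq\Phi(t)$.
\end{lemma}

\begin{proof}
We bound both terms in \eqref{e:tau-upper}. By \eqref{e:valley} and Lemma \ref{l:spacing}, the minimum of $\Phi(t)-mt$ on $[p_j,p_{j+1}]$ is
\[
r_j-mt_j=\Big(\frac1{15}-\frac{x_j}3\Big)p_j\geq0.
\]
Thus $mt\leq\Phi(t)$. Next let $p\in[q^j,q^{j+1})$. Since $\xi_j(p_j)$ is the point of the interval $\xi_j([q^j,q^{j+1}])$ nearest to $s$,
\[
L|s-\xi(p)|\geq L|\xi_j(p_j)-\xi_j(p)|=\tfrac{12}{5}|p-p_j|=(1+L)|p-p_j|.
\]
Therefore $p-L|t-p|-L|s-\xi(p)|\leq p_j-L|t-p_j|\leq\Phi(t)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:ray}(3)]
If $r\leq Ls$, then $B_\tau(s,r)$ contains $[s-r/L,s+r/L]$, which has length $10r/7>cr$. Suppose that $r>Ls$. Then the ball contains $[0,s]$, and by Lemma \ref{l:zigzag} it contains $\{t>0:\Phi(t)\leq r\}$.

Choose $j$ with $p_{j-1}\leq r<p_j$. On $(0,p_{j-1}]$, we have $\Phi(t)\leq t\leq r$. On $[p_{j-1},p_j]$, we have $\Phi(t)\leq r$ as long as $t\leq p_j-(p_j-r)/L$. On $[p_j,p_{j+1}]$, \eqref{e:valley} gives a further interval of length $2(r-r_j)_+/L$ on which $\Phi\leq r$. Thus
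\[
|B_\tau(s,r)|-cr\geq p_j-\frac{p_j-r}{L}+\frac{2(r-r_j)_+}{L}-cr.
\]
As a function of $r\in\RR$, the right side has slope $1/L-c<0$ to the left of $r_j$ and slope $3/L-c>0$ to the right. Its minimum is therefore
\[
p_j\Big[\Big(1-\frac{x_j}{7}\Big)-c\Big(1-\frac{x_j}{5}\Big)\Big].
\]
The bracket is increasing in $x_j$, and at $x_j=1/8$ it equals $\frac{55}{56}-\frac{275}{273}\cdot\frac{39}{40}=0$. By Lemma \ref{l:spacing}, the minimum is nonnegative.
\end{proof}

\section{Opening gaps at the dyadic rationals}\label{s-gaps}

We now place two copies of the ray on opposite sides of a gap. For $s,t\in\RR^*$, define
\[
H(t)=\sgn(t)\max\{|t|,1\},\qquad\rho(s,t)=\max\big\{L|H(s)-H(t)|,\ \tau(|s|,|t|)\big\}.
\]
By Proposition \ref{p:ray}(1), we have $m|s-t|\leq\rho(s,t)\leq L|s-t|$ when $st>0$, and $\rho(s,t)=L|H(s)-H(t)|$ when $st<0$. Hence $\rho$ is a gap metric. The same part of the proposition, together with $m=2L/3$, gives
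\begin{equation}\label{e:linear}
\rho(s,t)=L|s-t|\quad\text{if }\tfrac13\leq s/t\leq3\quad\text{or}\quad\min\{|s|,|t|\}\geq1.
\end{equation}

\begin{lemma}\label{l:gap}
We have $A_1(\rho)\leq1$ and $b_1(\rho)\geq c/2$.
\end{lemma}

\begin{proof}
If $U$ lies on one side of $0$, then $|U|\leq\diam_\rho U$ by Proposition \ref{p:ray}(2). If $U$ meets both sides, then $|U|\leq\sup U-\inf U\leq L^{-1}\diam_\rho U$. This proves the first claim.

For the second, we must show that $|B_\rho(s,r)|\geq cr$. By symmetry, assume that $s>0$, and write $\hat s=H(s)$. There are three cases.

\emph{Case 1.} Suppose that $r\leq Ls$. Then the ball contains $(s-r/L,s+r/L)$, which has length $10r/7$.

\emph{Case 2.} Suppose that $Ls<r<L(\hat s+1)$. By Proposition \ref{p:ray}(3), it suffices to show that $L|H(t)-H(s)|\leq r$ whenever $t>0$ and $\tau(s,t)\leq r$. This is clear if $L|t-s|\leq r$. Otherwise $t>s$, and $mt\leq r$ by Proposition \ref{p:ray}(1). Since $r<2L\hat s$,
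\[
L|H(t)-H(s)|=(Lt-L\hat s)_+\leq\tfrac32r-\tfrac12r=r.
\]

\emph{Case 3.} Suppose that $r\geq L(\hat s+1)$. Then the ball contains $(0,s+r/L]$. It also contains $[\hat s-r/L,0)$, because $r/L-\hat s\geq1$. Since $\hat s-s\leq1\leq r/(2L)$, its measure is at least $3r/(2L)=15r/14>cr$.
\end{proof}

\begin{lemma}\label{l:iterate}
For every irrational $a\in(0,1/64)$, there is an iteration of $\rho$ with parameters $(a,1/4,2)$.
\end{lemma}

\begin{proof}
We first rewrite $\rho$ using a function with compact support. Let $u(t)=\min\{|t|,(8-|t|)_+\}$. We claim that
\begin{equation}\label{e:local-rho}
\rho(s,t)=\max\big\{L|H(s)-H(t)|,\ \tau(u(s),u(t))\big\}.
\end{equation}
If $|s|,|t|\leq4$, this is the definition. If $|s|,|t|\geq1$, both sides equal $L|s-t|$. Up to symmetry, the remaining case is $|s|<1$ and $|t|>4$. Then both $\tau(|s|,|t|)$ and $\tau(u(s),u(t))$ are at most $|t|\leq L(|t|-1)\leq L|H(s)-H(t)|$. This proves \eqref{e:local-rho}.

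Put $\delta=1/4$. The \emph{window} of $z\in\cZ_j$ is $I_z=[z-8a_j,z+8a_j]$. Distinct windows of generation $j$ are more than $\delta2^{-j}$ apart. For $t\in I_z\cap\Omega$, define
\begin{equation}\label{e:Hj}
H_j(t)=z+a_jH\Big(\frac{t-z}{a_j}\Big),\qquad u_j(t)=u\Big(\frac{t-z}{a_j}\Big).
\end{equation}
Outside the windows of generation $j$, put $H_j(t)=t$ and $u_j(t)=0$. Since $a$ is irrational, $H_j$ maps $\Omega$ into $\Omega$. Starting from $d_{-1}(s,t)=L|s-t|$, define pseudometrics on $\Omega$ by
\[
d_j(s,t)=\max\big\{d_{j-1}(H_j(s),H_j(t)),\ a_j\tau(u_j(s),u_j(t))\big\}.
\]

We prove (II) by induction on $j$. The first step is the following observation:
\begin{equation}\label{e:straight}
d_{j-1}(s,t)=L|s-t|\ \text{ on }J'\cap\Omega
\end{equation}
whenever $J'$ is an interval of length at most $\delta2^{1-j}$ containing a point $z\in\cZ_j$. For $j=0$, this is the definition. For $j\geq1$, the induction hypothesis gives $d_{j-1}=\rho_{z'}$ on $J'\cap\Omega$ for some $z'\in2^{1-j}\ZZ$. As $|z-z'|\geq2^{-j}\geq2|J'|$, we have $\frac13\leq(s-z')/(t-z')\leq3$ for $s,t\in J'$. So \eqref{e:straight} follows from \eqref{e:linear}.

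Now let $|J|\leq\delta2^{-j}$. Suppose that $J$ meets a window $I_z$ of generation $j$. Then $J$ meets no other such window and contains no point of $2^{-j}\ZZ\setminus\{z\}$, and \eqref{e:Hj} holds throughout $J\cap\Omega$. The interval $J'=J\cup I_z$ has length at most $\delta2^{1-j}$ and contains $H_j(J\cap\Omega)$. By \eqref{e:straight} and \eqref{e:local-rho}, $d_j=\rho_z$ on $J\cap\Omega$.

Suppose instead that $J$ meets no window of generation $j$. Then $J\cap\cZ_j=\emptyset$ and $d_j=d_{j-1}$ on $J\cap\Omega$. If $j\geq1$, (II) follows from the induction hypothesis. If $j=0$, it holds with $z=0$ by \eqref{e:linear}.

Finally, \eqref{e:straight} with $J'=I_z$ gives $d_{j-1}(t,H_j(t))\leq La_j$ for all $t\in\Omega$. Also $\tau(u_j(s),u_j(t))\leq4$. Hence $|d_j-d_{j-1}|\leq4a_j$, which is (I) with $M=2$.
\end{proof}

\section{Almost isometric embeddings of Cantor sets}\label{s-embed}

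The preceding sections already yield a compact metric space with $\sigma_1>1/2$. To move it into a normed space of finite dimension, we need an embedding with distortion close to $1$. As in Assouad's embedding theorem \cite{Assouad}, one coordinate will serve many widely separated scales. To keep those scales from interfering, we replace distance functions by averages of locally constant functions.

\begin{proposition}\label{p:embed}
Suppose that $(X,d)$ is bi-Lipschitz equivalent to $\cC$. For every $\eta\in(0,1)$, there exist $n\in\NN$ and $F:X\to\ell_\infty^n$ such that
\[
(1-\eta)d(x,y)\leq\|F(x)-F(y)\|_\infty\leq(1+\eta)d(x,y)\quad\text{for all }x,y\in X.
\]
\end{proposition}

\begin{proof}
Identify $X$ with $\cC$, and choose $\Lambda\geq1$ with $\Lambda^{-1}2^{-|x\wedge y|}\leq d(x,y)\leq\Lambda2^{-|x\wedge y|}$. Let $x^l$ be obtained from $x$ by keeping the first $l$ digits and setting the others to $0$. Then $d(x,x^l)\leq\Lambda2^{-l}$. Fix $h\in\NN$ so large that $\theta:=\Lambda^22^{-h}\leq\eta/5$, and put $N=2^h$.

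For $i\geq0$ and $w\in\{0,1\}^{2h}$, let $S_{i,w}$ be the set of sequences whose digits in places $i+1,\dots,i+2h$ form the word $w$ and whose later digits vanish. Define
\[
g_{i,w}(x)=\dist(x,S_{i,w}),\qquad G_{i,w}(x)=\frac1N\sum_{l=i+2h+1}^{i+2h+N}g_{i,w}(x^l).
\]
Both functions take values in $[0,\Lambda2^{-i}]$, and $|G_{i,w}-g_{i,w}|\leq\Lambda2^{-i-2h}$. The map $F$ has one coordinate for each word $w$ and each residue class modulo $3h+N$. That coordinate is the sum of $G_{i,w}$ over all $i\geq0$ in the class.

Fix $x\neq y$, and write $e=|x\wedge y|$ and $D=d(x,y)$. If $l\leq e$, then $x^l=y^l$. If $l>e$, then $d(x^l,y^l)\leq D+2\Lambda2^{-l}$. Hence, for all $i$ and $w$,
\[
|G_{i,w}(x)-G_{i,w}(y)|\leq D+2\Lambda2^{-e}/N\leq(1+2\theta)D.
\]
This difference vanishes when $i\leq e-2h-N$. For fixed $w$, its sum over all $i>e+h$ is at most $\Lambda2^{-e-h}\leq\theta D$. Each residue class contains at most one index in the remaining range
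\begin{equation}\label{e:range}
e-2h-N<i\leq e+h.
\end{equation}
Therefore $\|F(x)-F(y)\|_\infty\leq(1+3\theta)D$.

For the lower bound, take $i=\max\{e-h,0\}$. This index satisfies \eqref{e:range} and $\Lambda2^{-i-2h}\leq\theta D$. Choose $w$ so that $x^{i+2h}\in S_{i,w}$. Then $g_{i,w}(x)\leq\theta D$ and $d(y,x^{i+2h})\geq(1-\theta)D$. The set $S_{i,w}$ has other points only if $i=e-h>0$. Each of them differs from $y$ within the first $i$ places, so its distance from $y$ is at least $\Lambda^{-1}2^{h-e}\geq\Lambda2^{-e}\geq D$. Thus $g_{i,w}(y)\geq(1-\theta)D$, and $G_{i,w}(y)-G_{i,w}(x)\geq(1-4\theta)D$. The coordinate containing $G_{i,w}$ gives $\|F(x)-F(y)\|_\infty\geq(1-5\theta)D$.
\end{proof}

\section{Proof of Theorem \ref{t-main}}\label{s-proof}

Let $\rho$ be the gap metric from \S\ref{s-gaps}. By Lemma \ref{l:gap},
\[
\frac{b_1(\rho)}{A_1(\rho)}\geq\frac{275}{546}>0.5036.
\]
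Apply Lemma \ref{l:iterate} and Proposition \ref{p:transfer} with $k=1$ and a small irrational $a$. We obtain a space $X$, bi-Lipschitz equivalent to $\cC$, such that $\Haus^1(X)<\infty$ and $\lD1(X,x)\geq0.5036$ for every $x\in X$. In particular, $\Haus^1(X)>0$. Let $F:X\to\ell_\infty^n$ be given by Proposition \ref{p:embed} with $\eta=10^{-4}$, and put $E=F(X)$. By \eqref{e:distort}, $E$ has lower density at least $0.503$ at each of its points. By Lemma \ref{l:pu}, $E$ is purely $1$-unrectifiable. This proves Theorem \ref{t-main}.

\begin{proof}[Proof of Corollary \ref{c-main}]
The first claim follows from \eqref{e:distort}, because $\|v\|_\infty\leq\|v\|_p\leq n^{1/p}\|v\|_\infty$.

For the second, choose a basis of the first layer $V_1$ of the Lie algebra of $G$. Give $V_1$ the associated supremum norm, so that $E\subset V_1$ isometrically. Let $\pi:G\to V_1$ be the projection onto the first layer, which is a homomorphism, and let $N_0$ be any homogeneous norm on $G$. For every $\varepsilon>0$,
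\[
N_\varepsilon(g)=\max\{\|\pi(g)\|_\infty,\ \varepsilon N_0(g)\}
\]
is again a homogeneous norm. It suffices to embed $E$ isometrically in $(G,N_\varepsilon)$ for some $\varepsilon$.

Identify $X$ with $\cC$ and use the truncations $x^l$ from \S\ref{s-embed}. Define
\[
g_0(x)=\exp F(x^0),\qquad g_{l+1}(x)=g_l(x)\exp\big(F(x^{l+1})-F(x^l)\big).
\]
With constants independent of $x$ and $l$, we have $N_0(g_l(x)^{-1}g_{l+1}(x))\lesssim2^{-l}$. Hence $g_l(x)$ converges to a point $g(x)$, and $\pi(g(x))=F(x)$. If $e=|x\wedge y|$, then $g_e(x)=g_e(y)$, and so
\[
N_0(g(x)^{-1}g(y))\lesssim2^{-e}\lesssim\|F(x)-F(y)\|_\infty.
\]
For small $\varepsilon$, it follows that $N_\varepsilon(g(x)^{-1}g(y))=\|F(x)-F(y)\|_\infty$ for all $x,y\in X$.
\end{proof}

\section{Spiral edges in Euclidean space}\label{s-euclid}

We turn to Theorem \ref{t-euclid}. Fix $k\geq2$ and identify $\RR^2$ with $\CC$. Our aim is to find a planar curve with a gap whose induced metric satisfies $b_k/A_k>1/2$, and then to iterate it inside the plane. In this section, implicit constants and the positive constants $c_1,c_2,\dots$ depend only on $k$. The parameter $\varepsilon>0$ is assumed to be small, depending on $k$.

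\subsection{Construction of the curve}
Put $\lambda=\sqrt{1+\varepsilon^2}$, $t_*=10/3$, and $R=t_*/\lambda\in[3,10/3]$. For $t>0$ and $h>0$, define
\[
h(t)=\begin{cases}t/\lambda,&t\leq t_*,\\ R+t-t_*,&t\geq t_*,\end{cases}
\qquad
\psi(h)=\begin{cases}h\,e^{i\varepsilon\log(h/R)},&h\leq R,\\ h,&h\geq R.\end{cases}
\]
Let $\phi:\RR^*\to\CC$ be the odd function with $\phi(t)=1+\psi(h(t))$ for $t>0$. This curve has unit speed. It consists of two horizontal rays that end in logarithmic spirals about $\pm1$. Put $\rho(s,t)=|\phi(s)-\phi(t)|$. Then
\begin{equation}\label{e:sp-upper}
\rho(s,t)\leq|s-t|+2\chi_{\{st<0\}}.
\end{equation}

For a lower bound, note that $|\psi(h)-\psi(h')|\geq|h-h'|$. Also, for $h\leq R$,
\[
h-\operatorname{Re}\psi(h)\leq\tfrac12\varepsilon^2h\log^2(R/h)\leq2Re^{-2}\varepsilon^2\leq\tfrac12.
\]
Hence $\rho(s,t)\geq1+h(|s|)+h(|t|)$ when $st<0$. It follows that $\rho$ is a gap metric and that
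\[
P:(\RR^*,\rho)\times\RR^{k-1}\to\RR^k,\qquad P(t,y)=\big(\sgn(t)(h(|t|)+\tfrac12),\,y\big)
\]
is $1$-Lipschitz. We will also use the identity
\begin{equation}\label{e:defect}
|\psi(h)-\psi(h')|^2=(h-h')^2+4hh'\sin^2\Big(\frac\varepsilon2\log\frac h{h'}\Big)\quad\text{for }h,h'\leq R.
\end{equation}

\subsection{Measure of balls}

\begin{lemma}\label{l:sp-balls}
We have $b_k(\rho)\geq\frac\lambda2(1-c_1\varepsilon^3)$.
\end{lemma}

\begin{proof}
By symmetry, it suffices to consider a ball $B$ with center $(s,0)$, where $s>0$, and radius $r$. By \eqref{e:sp-upper}, $B$ contains the part of the Euclidean ball with the same center and radius that lies in $\{t>0\}$.

If $s\geq\varepsilon r$, this gives $|B|-\frac12\omega_kr^k\gtrsim\varepsilon r^k$. If $s<\varepsilon r$ and $r\geq3$, then $s+2\leq3r/4$, and $B$ also contains the cap
\[
\{(t,y):t<0,\ (|t|+s+2)^2+|y|^2\leq r^2\},
\]
whose volume is $\gtrsim r^k$. Since $\lambda-1\leq\varepsilon^2$, in both cases $|B|\geq\frac\lambda2\omega_kr^k$.

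It remains to treat the case $s<\varepsilon r$ and $r<3$. We claim that
\[
|\psi(h)-\psi(h')|\leq(1+e^{-1/\varepsilon})\max\{h,h'\}\quad\text{for }h,h'\leq R.
\]
Indeed, if $\varepsilon|\log(h/h')|\leq1$, then the angle between $\psi(h)$ and $\psi(h')$ is less than $\pi/3$, and their distance is at most $\max\{h,h'\}$. Otherwise $\min\{h,h'\}\leq e^{-1/\varepsilon}\max\{h,h'\}$, and the triangle inequality applies.

Put $h_0=h(s)\leq\varepsilon r$ and $r'=r/(1+e^{-1/\varepsilon})<R$. In the coordinates $(h,y)$, the ball $B$ contains
\[
\{(h,y):h>0,\ \max\{h,h_0\}^2+|y|^2\leq r'^2\}.
\]
The part of the half-ball of radius $r'$ that this set omits lies in
\[
\{(h,y):0<h<h_0,\ r'^2-h_0^2<|y|^2\leq r'^2\},
\]
which has volume $\lesssim\varepsilon^3r^k$. Since $dt=\lambda\,dh$ for $h<R$ and $e^{-1/\varepsilon}\lesssim\varepsilon^3$, the lemma follows.
\end{proof}

\subsection{Sets of given diameter}
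The next lemma is the place where $k\geq2$ is essential.

\begin{lemma}\label{l:sp-diam}
We have $A_k(\rho)\leq\lambda(1-c_2\varepsilon^2)$.
\end{lemma}

\begin{proof}
By inner regularity, it suffices to consider a compact set $U\subset\RR^*\times\RR^{k-1}$ of diameter $D>0$. Put
\[
V=\omega_k(D/2)^k,\qquad K=P(U),\qquad K_0=K\cap\{|x_1|\leq R+\tfrac12\}.
\]
Then $\diam K\leq D$, so $|K_0|\leq|K|\leq V$. By a change of variables,
\[
|U|=|K|+(\lambda-1)|K_0|.
\]
Since $\lambda-1\sim\varepsilon^2$, it is enough to prove that
\begin{equation}\label{e:alternative}
V-|K_0|\gtrsim V\qquad\text{or}\qquad V-|K|\gtrsim\varepsilon^2V.
\end{equation}

We have $|K_0|\lesssim D^{k-1}$. So the first alternative holds if $D>D_0$, for a suitable $D_0$ depending only on $k$. Assume that $D\leq D_0$. Fix a positive $\kappa\leq\min\{1/200,1/(4D_0)\}$, depending only on $k$, so that
\begin{equation}\label{e:kappa}
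\big|\{x\in\RR^k:|x|\leq\tfrac12+\kappa,\ x_1\leq\tfrac38\}\big|<\omega_k2^{-k}.
\end{equation}
Let $\beta$ be given by Lemma \ref{l:stable}. If $|K|<(1-\beta)V$, the first alternative again holds. We may therefore assume that $K$ lies within Hausdorff distance $\kappa D\leq1/4$ of a ball $B(w,D/2)$.

The set $K$ misses the slab $\{|x_1|<1/2\}$. Hence the ball misses $\{|x_1|<1/4\}$, and by symmetry we may assume that it lies in $\{x_1\geq1/4\}$. It follows that $K\subset\{x_1\geq1/2\}$. Consequently,
\[
h_w:=w_1-\tfrac12\geq(\tfrac12-\kappa)D.
\]

\emph{Case 1.} Suppose that $h_w+\frac38D\geq R$. Then
\[
K_0\subset B(w,(\tfrac12+\kappa)D)\cap\{x_1\leq w_1+\tfrac38D\},
\]
and \eqref{e:kappa} gives the first alternative in \eqref{e:alternative}.

\emph{Case 2.} Suppose that $h_w+\frac38D<R$. Consider points $x,x'\in K$ whose difference $v=x-x'$ satisfies
\[
|v|\geq(1-\kappa)D\quad\text{and}\quad D/4\leq v_1\leq D/2.
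\]
Both points lie in $B(w,(\frac12+\kappa)D)$. By the parallelogram law, their midpoint is within distance $\sqrt{2\kappa}\,D\leq D/10$ of $w$. Thus $h=x_1-\frac12$ and $h'=x_1'-\frac12$ differ from $h_w$ by at most $D/10+D/4$. This gives
\[
D/8\leq h'<h<R\quad\text{and}\quad h/h'=1+v_1/h'\leq5.
\]
Since $\log(h/h')\geq(h-h')/h$, the last term in \eqref{e:defect} is $\gtrsim\varepsilon^2(h-h')^2\gtrsim\varepsilon^2D^2$. The preimages of $x$ and $x'$ in $U$ are at distance at most $D$. We conclude that $|v|\leq(1-c_3\varepsilon^2)D$.

When $c_3\varepsilon^2\leq\kappa$, we have shown that $K-K\subset B(0,D)$ misses the set
\[
\{v\in\RR^k:(1-c_3\varepsilon^2)D<|v|\leq D,\ D/4\leq v_1\leq D/2\}.
\]
Because $k\geq2$, this set has volume $\gtrsim\varepsilon^2D^k$. Now \eqref{e:BM} gives the second alternative in \eqref{e:alternative}.
\end{proof}

By Lemmas \ref{l:sp-balls} and \ref{l:sp-diam}, we may now fix $\varepsilon$ so that
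\begin{equation}\label{e:gain}
b_k(\rho)/A_k(\rho)>1/2.
\end{equation}

\subsection{Polygonal approximation}
To iterate inside the plane, we replace $\phi$ by a polygonal curve that agrees with the real axis far from the gap and whose vertices avoid the dyadic rationals. For an integer $N\geq8$, let
\[
\mathcal V_N=\{2^il/3:\ i,l\in\ZZ,\ 3\nmid l,\ |l|\leq N\}.
\]
This set is symmetric, invariant under multiplication by $2$, and locally finite in $\RR^*$. We need two further properties.

First, if $t\in(0,\infty)\setminus\mathcal V_N$, then the component of $(0,\infty)\setminus\mathcal V_N$ containing $t$ has length at most $8t/N$. To see this, choose $i$ with $N/4<3t2^{-i}\leq N/2$, and note that consecutive admissible values of $l$ differ by at most $2$. Second,
\begin{equation}\label{e:avoid}
|v-w|\geq2^{-j}/(2N)\quad\text{for all }v\in\mathcal V_N\cup\{0\}\text{ and }w\in2^{-j}\ZZ\setminus\{0\}.
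\end{equation}
This is clear if $|v|\leq2^{-j-1}$. Otherwise, $v=2^il/3$ with $2^i/3\geq2^{-j}/(2N)$, and $v-w$ is a nonzero integer multiple of $\min\{2^i,2^{-j}\}/3$.

\begin{lemma}\label{l:polygon}
There exist $N\geq8$, $T\geq1$, and a map $\tilde\phi:\RR^*\to\CC$ such that:
\begin{enumerate}
\item $\tilde\phi$ is affine with unit speed on each component of $\RR^*\setminus\mathcal V_N$;
\item $\tilde\phi(t)=t$ whenever $|t|\geq T$;
\item $\tilde\rho(s,t)=|\tilde\phi(s)-\tilde\phi(t)|$ is a gap metric with $b_k(\tilde\rho)/A_k(\tilde\rho)>1/2$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $(0,t_*)$, we have $\phi'=e^{i\alpha}$, where $\alpha(t)=\varepsilon\log(t/t_*)+\arctan\varepsilon$. For $t\geq t_*$, we have $\phi(t)=t+g$, where $g=1+R-t_*\in(0,1)$. We will absorb the offset $g$ with a long, shallow bend. Let $N\geq16$ be a large power of $2$, and define $\vartheta\in(0,\pi/2)$ by $2N(1-\cos\vartheta)=g$. The points $t_*$, $N/3$, $4N/3$, and $7N/3$ all belong to $\mathcal V_N$.

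Define a step function $\tilde\alpha$ on $(0,\infty)$ as follows. On each component of $(0,t_*)\setminus\mathcal V_N$, let it be the value of $\alpha$ at the right endpoint. Let $\tilde\alpha=\vartheta$ on $(N/3,4N/3)$, let $\tilde\alpha=-\vartheta$ on $(4N/3,7N/3)$, and let $\tilde\alpha=0$ elsewhere. Let $\tilde\phi$ be the odd function with
\[
\tilde\phi(t)=t+\int_t^\infty\big(1-e^{i\tilde\alpha(u)}\big)\,du\quad\text{for }t>0.
\]
Then (1) holds, and (2) holds with $T=7N/3$.

Put $\eta_N=\max\{8\varepsilon/N,\vartheta\}$, which tends to $0$ as $N\to\infty$. We have $|\tilde\phi'-\phi'|\leq\eta_N$ almost everywhere. By the choice of $\vartheta$,
\[
|\tilde\phi(0+)-\phi(0+)|=\Big|\int_0^{t_*}\big(e^{i\alpha}-e^{i\tilde\alpha}\big)\Big|\leq t_*\eta_N.
\]
Therefore $|\tilde\rho(s,t)-\rho(s,t)|\leq7\eta_N(|s-t|+\chi_{\{st<0\}})$. By \eqref{e:gap}, $\tilde\rho/\rho\to1$ uniformly off the diagonal as $N\to\infty$. Hence $A_k(\tilde\rho)\to A_k(\rho)$ and $b_k(\tilde\rho)\to b_k(\rho)$, and (3) follows from \eqref{e:gain} for large $N$.
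\end{proof}

\subsection{Proof of Theorem \ref{t-euclid}}
Let $N$, $T$, and $\tilde\phi$ be given by Lemma \ref{l:polygon}. Put $\delta=1/(8N)$ and $M=\sup_t|\tilde\phi(t)-t|$, and let $a\leq\delta/T$ be a negative power of $2$. Starting from $\gamma_{-1}(t)=t$, we construct maps $\gamma_j:\RR\setminus2^{-j}\ZZ\to\CC$ for $j\geq0$. Each $\gamma_j$ will be affine with unit speed on every interval that is disjoint from
\[
\mathcal B_j=2^{-j}\ZZ+(\mathcal V_N\cup\{0\}).
\]

Suppose that $\gamma_{j-1}$ has been defined. For $z\in\cZ_j$, let $O_z$ be the open interval of radius $4\delta2^{-j}$ about $z$. These intervals are pairwise disjoint. If $j\geq1$, they miss $\mathcal B_{j-1}$ by \eqref{e:avoid}. So for every $j\geq0$, the map $\gamma_{j-1}$ is affine with unit speed on each $O_z$. Define
\[
\gamma_j(t)=\gamma_{j-1}(z)+\gamma_{j-1}'(z)\,a_j\,\tilde\phi\Big(\frac{t-z}{a_j}\Big)\quad\text{for }t\in O_z\setminus\{z\},
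\]
and let $\gamma_j=\gamma_{j-1}$ elsewhere. Then $|\gamma_j-\gamma_{j-1}|\leq Ma_j$, and the two maps agree outside the windows $[z-Ta_j,z+Ta_j]$, whose radii are at most $\delta2^{-j}$. Since $a_j\mathcal V_N=\mathcal V_N$, all new vertices lie in $\mathcal B_j$. This completes the inductive step.

We claim that $d_j(s,t)=|\gamma_j(s)-\gamma_j(t)|$ is an iteration of $\tilde\rho$ with parameters $(a,\delta,M)$. Condition (I) holds because $|d_{j+1}-d_j|\leq2Ma_{j+1}$. For (II), let $|J|\leq\delta2^{-j}$. If $J$ meets the window of some $z\in\cZ_j$, then $J\subset O_z$. Hence $d_j=\tilde\rho_z$ on $J\cap\Omega$, and $J\cap2^{-j}\ZZ\subset\{z\}$. Otherwise, $J\cap\cZ_j=\emptyset$ and $d_j=d_{j-1}$ on $J\cap\Omega$. Then (II) follows by induction if $j\geq1$, and it holds with $z=0$ by Lemma \ref{l:polygon}(2) if $j=0$.

Choose $\sigma$ with $1/2<\sigma<b_k(\tilde\rho)/A_k(\tilde\rho)$, and take $a$ small enough for Proposition \ref{p:transfer} to apply. The maps $\gamma_j$ converge uniformly on $\Omega$ to a map $\gamma$, and $d(s,t)=|\gamma(s)-\gamma(t)|$. The space $X$ given by the proposition is therefore isometric to the closure of $\gamma(I\cap\Omega)$ in $\RR^2$. With this identification, the product metric on $Y=X\times\RR^{k-1}\subset\RR^{k+1}$ is the Euclidean metric.

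Let $E=X\times[0,1]^{k-1}$. By Proposition \ref{p:transfer}, $\Haus^k(E)<\infty$, and $\lD{k}(E,x)\geq\sigma$ for every $x\in X\times(0,1)^{k-1}$. In particular, $\Haus^k(E)>0$. The rest of $E$ is $\Haus^k$-null, because $\Haus^k\res Y$ is finite on bounded sets and invariant under translations of $\RR^{k-1}$. Finally, $E$ is purely $k$-unrectifiable by Lemma \ref{l:pu}. This proves Theorem \ref{t-euclid}.

\begin{thebibliography}{99}

\bibitem{Assouad} P.~Assouad, \emph{Plongements lipschitziens dans $\RR^n$}, Bull. Soc. Math. France \textbf{111} (1983), 429--448.

\bibitem{ident} M.~Badger, \emph{Generalized rectifiability of measures and the identification problem}, Complex Anal. Synerg. \textbf{5} (2019), Paper No.~2.

\bibitem{BLZ} M.~Badger, S.~Li, and S.~Zimmerman, \emph{Identifying 1-rectifiable measures in Carnot groups}, Anal. Geom. Metr. Spaces \textbf{11} (2023), Paper No.~20230102.

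\bibitem{BS} M.~Badger and R.~Schul, \emph{Multiscale analysis of 1-rectifiable measures II: Characterizations}, Anal. Geom. Metr. Spaces \textbf{5} (2017), 1--39.

\bibitem{Bes28} A.~S.~Besicovitch, \emph{On the fundamental geometrical properties of linearly measurable plane sets of points}, Math. Ann. \textbf{98} (1928), 422--464.

\bibitem{Bes38} A.~S.~Besicovitch, \emph{On the fundamental geometrical properties of linearly measurable plane sets of points (II)}, Math. Ann. \textbf{115} (1938), 296--329.

\bibitem{DGMV} C.~De~Lellis, F.~Glaudo, A.~Massaccesi, and D.~Vittone, \emph{Besicovitch's 1/2 problem and linear programming}, arXiv:2404.17536, 2024.

\bibitem{Dickinson} D.~R.~Dickinson, \emph{Study of extreme cases with respect to the densities of irregular linearly measurable plane sets of points}, Math. Ann. \textbf{116} (1939), 358--373.

\bibitem{Farag} H.~M.~Farag, \emph{Unrectifiable 1-sets with moderate essential flatness satisfy Besicovitch's $\frac12$-conjecture}, Adv. Math. \textbf{149} (2000), 89--129.

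\bibitem{Federer} H.~Federer, \emph{Geometric measure theory}, Springer, New York, 1969.

\bibitem{Kirchheim} B.~Kirchheim, \emph{Rectifiable metric spaces: local structure and regularity of the Hausdorff measure}, Proc. Amer. Math. Soc. \textbf{121} (1994), 113--123.

\bibitem{Marstrand} J.~M.~Marstrand, \emph{Hausdorff two-dimensional measure in 3-space}, Proc. London Math. Soc. (3) \textbf{11} (1961), 91--108.

\bibitem{Mattila75} P.~Mattila, \emph{Hausdorff $m$ regular and rectifiable sets in $n$-space}, Trans. Amer. Math. Soc. \textbf{205} (1975), 263--274.

\bibitem{Preiss} D.~Preiss, \emph{Geometry of measures in $\RR^n$: distribution, rectifiability, and densities}, Ann. of Math. (2) \textbf{125} (1987), 537--643.

\bibitem{PT} D.~Preiss and J.~Ti\v{s}er, \emph{On Besicovitch's $\frac12$-problem}, J. London Math. Soc. (2) \textbf{45} (1992), 279--287.

\bibitem{Rigot} S.~Rigot, \emph{Isodiametric inequality in Carnot groups}, Ann. Acad. Sci. Fenn. Math. \textbf{36} (2011), 245--260.

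\bibitem{Schechter} A.~Schechter, \emph{Regularity and other properties of Hausdorff measures}, Ph.D. thesis, University of London, 2002.

\bibitem{Schneider} R.~Schneider, \emph{Convex bodies: the Brunn--Minkowski theory}, second ed., Cambridge University Press, Cambridge, 2014.

\end{thebibliography}

\end{document}
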